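\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\def\tenv#1{\subsection{\bf #1}}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\PP}{\mathbf P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\bM}{\mathbb M}
\newcommand{\bS}{\mathbb S}
\newcommand{\fg}{\mathfrak g}
\newcommand{\Hyp}{{\rm Hyp}}
\newcommand{\End}{{\rm End}}
\newcommand{\Spin}{{\rm Spin}}
\newcommand{\Res}{{\rm Res}_{F/\Q}}

\begin{document}
\title[Spinor sheaves and Kuga--Satake varieties]{SPINOR SHEAVES AND THE HODGE CONJECTURE FOR KUGA--SATAKE VARIETIES OF LARGE DIMENSION}
\author{Claude}
\date{Autonomous unpublished manuscript}
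\maketitle

\begin{abstract}
We show that the elliptic surfaces in a seven-dimensional family, and their cyclic \'etale covers, are dominated by products of curves and have algebraic Kuga--Satake correspondences. We deduce the Hodge conjecture for all powers of certain simple abelian varieties of spin type of arbitrarily large dimension and, for every imaginary quadratic field, of certain simple abelian $16$-folds of Weil type.
\end{abstract}

\begin{center}{\sc Introduction}\end{center}

Two classical constructions give families of abelian varieties with Hodge classes that are not polynomials in divisor classes: that of Weil and that of Kuga and Satake. Lombardo \cite{Lo}, following Paranjape \cite{Pa}, showed that they are closely related. A fourfold of Weil type with discriminant one is a factor of the Kuga--Satake variety of a Hodge structure of rank $6$, and Kuga--Satake varieties in rank $10,14,\dots$ have factors of Weil type. The question behind these results is whether the classes in question are algebraic.

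In small dimension much is now known. Markman \cite{Ma} proved that Weil classes are algebraic on fourfolds and on split sixfolds. The Kuga--Satake correspondence is algebraic for many varieties with transcendental lattice of rank at most $6$ \cite{Pa,V1,Fl,FF}. In large dimension one has Schoen's cycles for the Weil classes of generalized Prym varieties \cite{Sc,GV}, and the recent proof of the Hodge conjecture for abelian varieties of CM type \cite{O,Mi}. (Two companion preprints of \cite{O}, on Weil eightfolds and on Kuga--Satake correspondences, were withdrawn in October 2026.) These results do not reach Hodge groups of spin type in higher rank, and we use none of them.

We study the elliptic surfaces
$$X:\quad y^2=x^3+f(u)x+g(u),\qquad v^2=h(u),$$
where $f,g,h$ have degrees $2,3,3$. We prove that they and their covers by isogenies of the base are dominated by products of curves (Theorem \ref{dpc}). For every $m\ge3$, a cyclic cover of degree $m$ carries a Hodge structure of type $(1,10,1)$ over $\Q(\cos 2\pi/m)$, and we prove that its Kuga--Satake correspondence is algebraic (Theorem \ref{ks}). This gives the Hodge conjecture for all powers of simple abelian varieties of dimension $8\varphi(m)$ whose Hodge classes are not generated by divisor classes and Weil classes (Theorem \ref{main}). To our knowledge these are the first such examples of spin type in unbounded dimension. In the last section we return to Lombardo's varieties of rank $10$. For every imaginary quadratic field $K$ we find a five-dimensional family of $16$-folds of Weil type whose very general member has endomorphism algebra $K$ and satisfies the Hodge conjecture, as do its powers. We do not settle the general problem for Weil classes or Kuga--Satake varieties: over $\Q$ our families have codimension three in their orthogonal period domains.

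The method is to perform the Kuga--Satake construction on sheaves. The first cohomology of the fibres of $X$ is an orthogonal object for convolution on the base curve. We construct its spinor module and prove that it has finite monodromy. Self-dual sheaves of this kind were studied by Katz \cite{K2}. The idea of passing to a covering of the convolution group is due to Kr\"amer \cite{Kr}, who constructed the corresponding characteristic cycles.

\section{Kuga--Satake varieties}

\tenv{Weil type} Let an imaginary quadratic field $K$ act, up to isogeny, on an abelian variety $A$ of dimension $2n$. If $\bigwedge_K^{2n}H^1(A,\Q)\subset H^{2n}(A,\Q)$ consists of Hodge classes, then $A$ is of Weil type and these are its Weil classes. Weil classes for other CM fields are defined in the same way.

\tenv{The construction}\label{cons} Let $F$ be a totally real field. Let $V$ be a rational Hodge structure of weight two with an action of $F$ and a polarization $-{\rm Tr}_{F/\Q}\,q$, where $q$ is $F$-bilinear. Assume that $V_\sigma=V\otimes_{F,\sigma}\C$ has type $(1,n,1)$ for every embedding $\sigma$. Let $C(V)$ be the Clifford algebra over $F$, with $v^2=q(v,v)$. For each $\sigma$ take an oriented orthonormal basis $e_1,e_2$ of the real plane in $V_\sigma^{2,0}\oplus V_\sigma^{0,2}$. The elements $e_1e_2$ define a polarizable Hodge structure of weight one on every finite $C(V)$-module, as in the case $F=\Q$ (see \cite{vG}).

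We shall meet only the form
$$V_0=\Hyp\oplus\Hyp\oplus\langle-1\rangle^{8},$$
where $\Hyp$ is the hyperbolic plane. If $V\cong V_0\otimes F$, then $C(V)=\End_F(W)$, where $W=W^+\oplus W^-$ is the sum of the half-spin modules, each of dimension $32$. We write $A=A^+\times A^-$ for an abelian variety with $H^1(A^\pm,\Q)=W^\pm$. Clifford multiplication gives the Kuga--Satake correspondence
$$\kappa:V\longrightarrow \End(W)(-1)\subset H^2(A\times\hat A,\Q).$$

\tenv{Lemma}\label{group} {\it Let $V\cong V_0\otimes F$ be the image of a self-adjoint algebraic projector on the second cohomology of a surface, and assume that $\kappa$ is algebraic. Let $T\subset V$ be the orthogonal complement of the Hodge classes. If the Hodge group of $T$ is $\Res SO(T)$, then the Hodge conjecture holds for all powers of $A$.}

\begin{proof}
Let $G\subset GL(W)$ be the group fixing all algebraic classes on powers of $A$. By theorems of Lieberman and Jannsen, the homological motives of complex abelian varieties form a semisimple Tannakian category (see \cite{An}). Hence every $G$-invariant class is algebraic.

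Applying $\kappa\otimes\kappa$ to the projector gives an algebraic tensor of maximal rank in $\kappa(V)\otimes\kappa(V)$, so $G$ normalizes $\kappa(V)$. By the Lefschetz $(1,1)$-theorem, $G$ commutes with $F$, with the projectors onto $W^\pm$ and with $\kappa(T^\perp)$, and it preserves the spinor bilinear form. Thus $G$ is contained in $\Res\Spin(T)$, which is the Hodge group of $A$.
\end{proof}

\section{Elliptic surfaces}

\tenv{The family} Let $\cB$ be the variety of triples $(f,g,h)$ of complex polynomials of degrees at most $2,3,3$ such that $h\Delta$ has nine distinct roots, where $\Delta=4f^3+27g^2$. Let $u_1,\dots,u_6$ be the roots of $\Delta$. Let $E=\C/\Lambda$ be the curve $v^2=h(u)$, with origin $o$ at infinity. The map $u:E\to\PP^1$ is branched at the roots $u'_1,u'_2,u'_3$ of $h$ and at $u'_4=\infty$.

The rational elliptic surface $y^2=x^3+fx+g$ has fibres $I_1$ at the $u_i$ and $I_0^*$ at $\infty$. The first cohomology of its fibres is a symplectic local system $\bM$, with transvections at the $u_i$ and monodromy $-1$ at $\infty$. Let $p:X\to E$ be the relatively minimal model of its pull-back. It has twelve singular fibres, over points $\pm t_1,\dots,\pm t_6$, and $K_X=p^*\cO(o)$. The involution $\iota:v\mapsto -v$ of $X$ lies over $-1$. The local system $u^*\bM$ is irreducible, since $p$ is not isotrivial.

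\tenv{Twisted cohomology}\label{tw} We write $j_*$ for the direct image across punctures. For a rank one local system $L$ on $E$, trivialized at $o$, put
$$V_L=H^1(E,j_*u^*\bM\otimes L)\subset H^2(X,p^*L),\qquad q_L(a,b)=\int_X a\cup\iota b .$$
Here $\iota$ maps $V_L$ to $V_{L^{-1}}$. The form $q_L$ is symmetric and nondegenerate. The inclusion is an equality if $L$ is nontrivial.

Let $U\cong{\rm Pic}^0(E)$ be the torus of unitary $L$. For $L\in U$, the map $a\mapsto\overline{\iota a}$ is a real structure on $V_L$, and $V_L^{2,0}=H^0(E,\cO(o)\otimes L)$ is a line. These lines form a bundle of degree $-1$ on $U$, the Fourier--Mukai transform of $\cO(o)$.

\tenv{A decomposition}\label{dec} The local system $\rho=u_*L$ is orthogonal of rank two, with reflections at the $u'_k$, and $V_L=H^1(\PP^1,j_*(\bM\otimes\rho))$. Divide $\PP^1$ into two discs, $D_1$ containing the $u_i$ and $D_2$ containing the $u'_k$. Let $\bM_0,\rho_0$ be the fibres at a base point $*$ on their common boundary. Let $\eta$ be the quadratic character on $D_2$ ramified only at $\infty$, and put
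$$N_1=H^1(D_1,j_*\bM),\qquad N_2=H^1(D_2,j_*(\rho\otimes\eta)).$$
Both $\bM$ and $\rho\otimes\eta$ have monodromy $-1$ along the boundary, so the boundary has no cohomology. Thus $N_1$ is orthogonal of dimension $6-2=4$, $N_2$ is symplectic of dimension $4-2=2$, and there is an orthogonal decomposition
\begin{equation}\label{split}
V_L=(N_1\otimes\rho_0)\oplus(\bM_0\otimes N_2).
\end{equation}
The space $N_1=H^1(\PP^1,j_*\bM)$ is spanned by the orthogonal complement of $D_4(-1)$ in $E_8(-1)$. Hence $N_1\cong\langle-1\rangle^4$ over $\Q$.

\tenv{Lemma}\label{w2} {\it The orthogonal bundle $(V_L)_{L\in U}$ has rank $12$ and $w_1=w_2=0$. For trivial $L$, the eigenspaces of $\iota$ for $+1$ and $-1$ have dimensions $4$ and $8$.}

\begin{proof}
The first summand of \eqref{split} is a sum of four copies of one orthogonal bundle. The second has structure group $SL_2\times SL_2=\Spin_4$. For trivial $L$, the invariant part is $H^1(\PP^1,j_*\bM)=N_1$.
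\end{proof}

\tenv{Cyclic covers}\label{cyc} Let $L$ have order $m\ge3$, and put $F=\Q(\cos2\pi/m)$. The choices of $L$ form a finite \'etale cover $\cB_m$ of $\cB$. Let $E_L\to E$ and $X_L\to X$ be the associated cyclic covers. The deck group and a lift of $\iota$ generate a dihedral group acting on $X_L$. Let $V\subset H^2(X_L,\Q)$ be the $\iota$-invariant part of the sum of the eigenspaces for the faithful characters of the deck group. It is an $F$-vector space, and the $V_\sigma$ are the spaces $V_{L^k}$ with $k\in(\Z/m)^*/\pm1$. So $V$ is as in \ref{cons}, of type $(1,10,1)$.

The decomposition \eqref{split} is defined over $F$, with $\rho_0$ totally positive. By Siegel's four square theorem, $\langle1\rangle^4$ is isometric to each of its totally positive multiples. The tensor product of two symplectic planes is $\Hyp\oplus\Hyp$. Hence $V\cong V_0\otimes F$.

\tenv{Independent points}\label{ind} The differential of $(f,g)\mapsto\Delta$ is injective when $f,g$ are coprime of degrees $2,3$. So a general sextic occurs as $\Delta$. For almost every point of $\cB$, in the sense of measure, the twelve real coordinates of $t_1,\dots,t_6\in\C$ in a basis of $\Lambda$ are therefore algebraically independent over $\Q$. We call such a point {\it independent}. Then $\Lambda+\sum\Z t_i$ is free of rank $8$, and two of its elements are proportional over $\R$ only if they are proportional over $\Q$.

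\section{Convolution}

\tenv{Perverse sheaves} Let $\cP$ be the category of complex perverse sheaves $K$ on $E$ such that $H^{\pm1}(E,K\otimes L)=0$ for all $L$. Put $K*K'=R{\rm sum}_*(K\boxtimes K')$. With this product $\cP$ is a neutral Tannakian category, equivalent to the category of perverse sheaves modulo the lisse ones \cite{KW,K2}. Its unit is the skyscraper sheaf $\delta_o$. The dual of $K$ is $K^\vee=[-1]^*\mathbb DK$, where $\mathbb D$ is Verdier duality. Each $\omega_L(K)=H^0(E,K\otimes L)$ is a fibre functor. The simple objects are the simple perverse sheaves which are not lisse.

The sheaf $\cF=j_*u^*\bM[1]$ is a simple object with $\omega_L(\cF)=V_L$. The involution $\iota$ and Poincar\'e duality give a morphism $\cF*\cF\to\delta_o$ which induces the forms $q_L$.

\tenv{Euler functions}\label{euler} The stalkwise Euler characteristic of $K\in\cP$ is the function
$$e(K)=\sum m_a[a]-r\epsilon .$$
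Here $r$ is the generic rank, $m_a\ge0$ is the dimension of the vanishing cycles at $a$, $[a]$ is the characteristic function of $a$, and $\epsilon$ is the constant function $1$. We have $e(K*K')=e(K)e(K')$ for the product given by $[a][b]=[a+b]$, $[a]\epsilon=\epsilon$ and $\epsilon^2=0$. In particular an invertible object has $r=0$, and so is a skyscraper $\delta_a$.

The Lefschetz formula for a cyclic permutation of $K^{*k}$ shows that the $k$-th Adams operation acts on Euler functions as the direct image under multiplication by $k$. It sends $[a]$ to $[ka]$ and $\epsilon$ to $k^2\epsilon$. Newton's identities then give
\begin{equation}\label{lambda}
\sum_k e\big({\textstyle\bigwedge^k}\cF\big)s^k=\Big(1-\frac{2\epsilon s}{(1+s)^2}\Big)\prod_{i=1}^6(1+s[t_i])(1+s[-t_i]).
\end{equation}

\tenv{The Fourier transform}\label{fourier} Let $E^\natural$ be the moduli space of line bundles with connection on $E$. It is an affine line bundle over ${\rm Pic}^0(E)$, and it retracts topologically onto $U$. Laumon \cite{La} and Rothstein \cite{Ro} give an equivalence
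$$D^b_{\rm coh}(\cD_E)\simeq D^b_{\rm coh}(\cO_{E^\natural})$$
which carries convolution to tensor product. The fibre at $L$ of the transform of $M$ is the de Rham cohomology of $M\otimes L$. The transforms of the $\delta_a$ are the line bundles of degree zero. As a complex of $\cO_E$-modules, the inverse transform of $\cW$ is $R{\rm pr}_{E*}(P^{-1}\otimes\cW)[1]$, where $P$ is the Poincar\'e bundle.

\section{Spinor sheaves}

In this section we fix an independent point of $\cB$.

\tenv{Proposition}\label{exist} {\it There are an object $\cS=\cS^+\oplus\cS^-$ of $\cP$ and a morphism $\mu:\cF*\cS\to\cS$ which makes each $\omega_L(\cS)$ the simple $C(V_L)$-module. Moreover $\cS*\cS\cong\bigwedge^\bullet\cF$, and $\cS^\pm*\cS^\pm$ is a summand of $\bigwedge^{\rm even}\cF$.}

\begin{proof}
The transform of the regular $\cD$-module of $\cF$ is an orthogonal vector bundle $\cV$ on $E^\natural$ with fibres $V_L$. The obstructions to a spin structure lie in $H^i_{\rm \acute et}(E^\natural,\Z/2)=H^i(U,\Z/2)$ for $i=1,2$, and vanish by Lemma \ref{w2}. Let $\cW=\cW^+\oplus\cW^-$ be a spinor bundle. It has trivial determinant and a Clifford multiplication. Also $\cW\otimes\cW\cong\bigwedge^\bullet\cV$, with $\cW^\pm\otimes\cW^\pm$ in the even part.

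Let $N$ be the inverse transform of $\cW$. It lies in degrees $-1$ and $0$, and $\cH^{-1}(N)$ is torsion free over $\cO_E$. Suppose $\cH^{-1}(N)\neq0$. Then $P_z^{-1}\otimes\cW$ has a nonzero section, where $z$ is the generic point of $E$. Its square is a nonzero section of $P_{2z}^{-1}\otimes\bigwedge^\bullet\cV$. This is impossible, because the inverse transform of $\bigwedge^\bullet\cV$ lies in degree zero. So $N$ is a coherent $\cD$-module.

The generic rank over $\cD$ of the inverse transform is additive on $K_0(E^\natural)=K_0({\rm Pic}^0E)$ and vanishes on $\cO$. Since $\det\cW$ is trivial, $[\cW]=64[\cO]$. Hence $N$ has rank zero over $\cD$, which on a curve means that it is holonomic. Let $\cS$ be its de Rham complex. The de Rham functor commutes with external products and proper direct images of holonomic modules, regular or not. So $\cS$ has the stated properties.
\end{proof}

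\tenv{Lemma}\label{sing} {\it The sheaf $\cS$ has generic rank $16$. Its singular points are $a_0+\sum_{i\in I}t_i$, for some $a_0\in E$ and all $I\subset\{1,\dots,6\}$, and each has $m_a=1$. On each of $\cS^+$ and $\cS^-$ the parity of $|I|$ is constant.}

\begin{proof}
Write $e(\cS)=\Pi-r\epsilon$. By \eqref{lambda},
$$2\cdot64\,r=2^{11},\qquad \Pi^2=\Big[-\sum t_i\Big]\prod(1+[t_i])^2 .$$
The coefficients of $\Pi$ are nonnegative. So for $a,a'$ in its support, $a+a'$ and $a-a'=(a+a')-2a'$ lie in the free group $\bigoplus\Z t_i$. A translate of $\Pi$ thus lies in a ring of Laurent polynomials, and we extract the square root there. If $a,a'$ belong to the same summand, then $a+a'$ and $2a'$ are singular points of $\bigwedge^{\rm even}\cF$. This gives the last assertion.
\end{proof}

\tenv{Lemma}\label{orth} {\it The pair $(\cS,\mu)$ is defined over $\Q$, and $\cS=j_*\bS[1]$ for an orthogonal local system $\bS$ whose local monodromies are reflections. The form on $\bS$ can be chosen so that the cup products $B:\omega_L(\cS)\times\omega_{L^{-1}}(\cS)\to\C$ satisfy}
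\begin{equation}\label{adj}
B(as,s')=-B(s,(\iota a)s')\qquad(a\in V_L).
\end{equation}

\begin{proof}
The Tannaka group of $\cF\oplus\cS$ is an extension of the reductive group of $\cF$ by a group of scalars. So $\cS$ is semisimple.

Let $(\cS',\mu')$ be another pair whose fibres are simple Clifford modules. The Clifford homomorphisms from $\omega_L(\cS)$ to $\omega_L(\cS')$ form a one-dimensional representation of the Tannaka group. By \ref{euler}, $\cS'\cong\cS*\delta_a$ as Clifford modules. If $\cS'$ has the same singular points as $\cS$, then $a$ is a torsion element of $\bigoplus\Z t_i$, so $a=o$.

This applies to all conjugates of $(\cS,\mu)$ under ${\rm Aut}(\C)$. The pair has only scalar automorphisms, and none once we fix a nonzero vector in one of its lines of vanishing cycles. Hence it descends to $\Q$.

It also applies to $\mathbb D\cS=[-1]^*\cS^\vee$, on whose fibres we let $a$ act as minus the transpose of $\iota a$. We obtain a rational self-duality $\cS\cong\mathbb D\cS$ satisfying \eqref{adj}.

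To find its sign, take $L$ trivial. Let $B_0$ be the spinor form with $B_0(as,s')=B_0(s,as')$; in dimension $12$ it is alternating. Let $\xi$ be the product of an orthogonal basis of the four-dimensional space of $\iota$-invariants. Then $a\xi=-\xi(\iota a)$, so $B(s,s')=B_0(s,\xi s')$ up to a scalar. Since $\xi$ is fixed by reversal, $B$ is alternating.

A skyscraper summand of $\cS$ would have a stalk of dimension one with a nondegenerate alternating form. So there is none, and $\cS=j_*\bS[1]$. An alternating cup product on $H^1$ comes from a symmetric form on $\bS$. Finally, an orthogonal transformation whose fixed space is a hyperplane is a reflection.
\end{proof}

\tenv{Proposition}\label{definite} {\it The form on $\bS$ is definite.}

\begin{proof}
For $L\in U$, the form $H(s,s')=iB(s,\bar s')$ on $\omega_L(\cS)$ is Hermitian. Split the resulting bundle over $U$ into a positive part $\cH^+$ and a negative part $\cH^-$. We compute $\deg\cH^+-\deg\cH^-$ in two ways.

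Let $e_1,\dots,e_{12}$ be a real orthogonal basis of $V_L$, with $e_1,e_2$ as in \ref{cons} and $e_k^2=-1$ for $k\ge3$. By \eqref{adj} each $e_k$ is skew-adjoint for $H$. Hence $H(ie_1e_2s,s')$ is a Hermitian form for which every $e_k$ is unitary. The $e_k$ generate a finite group acting irreducibly, so this form is definite. We may therefore take for $\cH^\pm$ the two eigenbundles of $e_1e_2$, of rank $32$. Clifford multiplication identifies one of them with the other tensored by $(V_L^{2,0})$. By \ref{tw},
$$|\deg\cH^+-\deg\cH^-|=32 .$$

Now let $\tau$ be the signature of $\bS$. Let $C_0\to E$ be a double cover branched at the $64$ singular points. The pull-back of $\bS$ extends to $C_0$. Then $[\cH^+]-[\cH^-]$ is the invariant part of the index of the family of signature operators of $C_0$ with coefficients in $\bS\otimes L$. By Lusztig's formula \cite{Lu}, the degree of the whole index is, up to sign,
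$$2\tau\int_{C_0\times U}\tfrac12c_1(P)^2=-4\tau .$$
By the equivariant index theorem for families \cite{AS}, the Chern character of the index evaluated at the covering involution is a sum over the fixed points $z$ of constant multiples of ${\rm ch}(P|_{z\times U})=1$. So the invariant and anti-invariant parts have the same degree, $\pm2\tau$. Thus $|\tau|=16$, which is the rank of $\bS$.
\end{proof}

\tenv{Theorem}\label{finite} {\it The local system $\bS$ has finite monodromy.}

\begin{proof}
We may assume the form positive. Call {\it root} a real vector of norm $2$ whose reflection is conjugate, in the monodromy group, to a local monodromy. Let $\Sigma\subset\C$ be the inverse image of the singular set. For a path $\gamma$ joining two points of $\Sigma$, let $n(\gamma)$ be the scalar product of the roots at its ends, transported along $\gamma$. It is defined up to sign. We show that these numbers are algebraic integers. We use that the monodromy eigenvalues of $\cS*\cS\cong\bigwedge^\bullet\cF$ are algebraic integers, as $\cF$ is defined over $\Z$. The fibre of $\cS*\cS$ at a general $z$ is $H^1$ of $E$ with coefficients in the sheaf $x\mapsto(j_*\bS)_x\otimes(j_*\bS)_{z-x}$.

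{\it Segments in a lattice direction.} Let $\lambda\in\Lambda$ be primitive, and move a general $z$ to $z+\lambda$ along a straight line. Cut $E$ along the circles of direction $\lambda$ through the singular points $a$ of the first factor and $z-a$ of the second. These circles are distinct by \ref{ind}, and they do not move. Compute cohomology with compact supports as a virtual representation of $\Z$. Each open annulus contributes zero. Each circle is a point and an open interval, and contributes $-[\bS_{z-a}]$. Therefore
$$[(\cS*\cS)_z[-1]]=2\sum_a[\bS_{z-a}].$$
So the monodromy of $\bS$ along any circle of direction $\lambda$ has integral eigenvalues. The monodromies just below and just above a singular point, with root $\theta$ and reflection $s_\theta$, are $T$ and $s_\theta T$. We have
$$\frac{\det(1-ts_\theta T)}{\det(1-tT)}=1+\sum_{k\ge1}(\theta,T^k\theta)\,t^k .$$
Hence $n(\gamma)$ is integral for the segment from $a$ to $a+k\lambda$ which passes all intermediate points on the same side.

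{\it Other segments.} Let $a,b\in\Sigma$ with $b-a\notin\Lambda$. If they belong to different summands $\cS^\pm$, their roots are orthogonal. Otherwise, by Lemma \ref{sing}, $b-a$ involves at least two of the $t_i$, with coefficients $\pm1$. We can then choose $c\in\Sigma$ with $c\pm(b-a)\notin\Sigma$, using one of these $t_i$ for each sign. By \ref{ind}, the line through $a,b$ contains no other point of $\Sigma$, and the parallel line through $c$ contains only $c$.

Let $D$ be a thin convex neighbourhood of $[a,b]$, and let $z-c$ run around $[a,b]$ inside $D$. On $D$ the second factor is the sum of a constant sheaf and the quadratic character ramified at $z-c$. The image of $H^1_c(D)\to H^1(D)$ is a subquotient of $H^1(E)$. It contains as a summand the middle convolution of $\bS|_D$ with the quadratic character. Middle convolution with this character changes the sign of each eigenvalue $\nu\ne\pm1$ of the monodromy around $[a,b]$ \cite[3.3]{K1}. So these eigenvalues are algebraic integers. Since $n([a,b])^2=2+\nu+\nu^{-1}$ for an eigenvalue $\nu$ of that monodromy, $n([a,b])$ is integral.

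{\it Conclusion.} Pushing a path across a point of $\Sigma$ changes $n(\gamma)$ by $\pm n(\gamma')n(\gamma'')$, where $\gamma',\gamma''$ are the two halves. By induction on the length, $n$ is integral for all segments, on whichever sides they pass intermediate points. The same holds for broken lines with one corner: move the corner to the chord, and use induction on the number of points of $\Sigma$ in the closed triangle.

Join a general base point to all points of $\Sigma$ by segments. The resulting roots have integral scalar products, and their reflections generate the image of $\pi_1(\C\setminus\Sigma)$. So any two roots have an integral scalar product. Its square is rational by Lemma \ref{orth}, and so lies in $\{0,\dots,4\}$. By compactness of the sphere there are finitely many roots. They span, because $\cS$ has no lisse subobject. The monodromy group permutes them, so it is finite.
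\end{proof}

\section{Products of curves}

\tenv{The rational map}\label{map} At an independent point, Clifford multiplication is an embedding $\cF\to\cS*\cS^\vee$ defined over $\Q$. By Theorem \ref{finite} there is a Galois cover $\pi:C\to E$ such that $\cS$ and $\cS^\vee$ are summands of $\pi_*\Q[1]$. (Their simple summands have multiplicity one, by Lemma \ref{sing}.) Let $\Phi:C\times C\to E$ be the map $\pi+\pi$. Then $\cS*\cS^\vee$ is a summand of $R\Phi_*\Q[2]$. Over a dense open subset of $E$ we get an embedding $R^1p_*\Q\to R^1\Phi_*\Q$.

By the theorem of the fixed part \cite{D1}, the space $M$ of morphisms between these two local systems is a Hodge structure, and $M\otimes R^1p_*\Q\to R^1\Phi_*\Q$ is a morphism of variations. It is injective, since $R^1p_*\C$ is irreducible. As $R^1p_*\Q$ has both types $(1,0)$ and $(0,1)$, the space $M$ has type $(0,0)$. A multiple of our embedding therefore comes from a homomorphism from the Jacobian of the generic fibre of $\Phi$ to the generic fibre of $p$. Composing with a multiple of an Abel--Jacobi map, we obtain a dominant rational map
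$$\phi:C\times C\dashrightarrow X$$
over $E$ which induces a nonzero multiple of $\cF\to\cS*\cS^\vee$.

\tenv{Theorem}\label{dpc} {\it Let $k$ be an algebraically closed field of characteristic different from $2,3$. Let $f,g,h\in k[u]$, with $\deg f\le2$, $\deg g\le3$, $\Delta\ne0$ and $h$ a separable cubic. For every isogeny $E'\to E$, the surface $y^2=x^3+fx+g$ over $E'$ is dominated by a product of two curves.}

\begin{proof}
A rational map from a product of curves to $E$ is a sum of maps from the factors. Pulling back both factors to $E'$, we reduce to $E'=E$.

Lift the coefficients to algebraically independent elements of $k[[t]]$, or of the Witt vectors in positive characteristic. There are independent points of $\cB$ with algebraically independent coefficients. So by \ref{map}, after a finite extension, the generic fibre is dominated by $C\times C$, where $C$ has a regular strictly semistable model. The square of this model has only ordinary double points. Blowing them up gives a regular model, whose special components are birational to products of curves.

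The valuation of the special fibre of our surface extends to a divisorial valuation on this model. If its centre is a component, we are done. Otherwise its residue field is ruled, by Abhyankar's theorem \cite{Ab}, and is again the function field of a product of curves.
\end{proof}

\tenv{Corollary} {\it For $f,g,h$ and $E'\to E$ as above over a finite field $k$ of characteristic at least $5$, the curve $y^2=x^3+fx+g$ over $k(E')$ satisfies the Birch and Swinnerton-Dyer conjecture.}

\begin{proof}
The Tate conjecture holds for surfaces dominated by products of curves, and implies the assertion (see \cite{Ul}; compare the towers of \cite{Be}).
\end{proof}

\tenv{Theorem}\label{ks} {\it For every $m\ge3$ and every point of $\cB_m$, the Kuga--Satake correspondence of $V\subset H^2(X_L,\Q)$ is algebraic.}

\begin{proof}
First take an independent point, and let $C_L=C\times_EE_L$. The map $\phi$ lifts to $C_L\times C_L\dashrightarrow X_L$. Take coefficients in $\Q(\zeta_m)$ and put $W'=\omega_L(\cS)$. Both $W'$ and $\omega_L(\cS^\vee)=W'^*(-1)$ are summands of the Hodge structure $H^1(C_L)$, so the projections onto them are algebraic. Pull-back, followed by these projections, is a nonzero multiple of Clifford multiplication
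$$V\otimes_F\Q(\zeta_m)\longrightarrow\End_{\Q(\zeta_m)}(W')(-1).$$
This map is thus algebraic, and in particular a morphism of Hodge structures.

As a Clifford module, $W'\cong W\otimes_F\Q(\zeta_m)$. On each eigenspace of $\Q(\zeta_m)$, the geometric and the Kuga--Satake actions of $z\in\C^*$ induce the same action on $C(V)$. Hence they differ by a scalar. The second has both eigenvalues $z,\bar z$ and the first has no others, so the scalar is $1$. Thus $W$ is a summand of the Hodge structure $W'$. Morphisms between first cohomology groups are algebraic, so $\kappa$ is algebraic.

The varieties $A$ form an abelian scheme over a finite cover of $\cB_m$. The locus where $\kappa$ is algebraic is a countable union of closed subvarieties. It contains almost every point, and hence every point.
\end{proof}

\section{Higher dimensions}

\tenv{Proposition}\label{mono} {\it The connected algebraic monodromy group of $V$ over $\cB_m$ is $\Res SO(V)$.}

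\begin{proof}
We use the notation of \ref{dec} and identify cohomology with intersection homology. Choose disjoint paths from $*$ to the $u_i$ in $D_1$ and to the $u'_k$ in $D_2$. Let $v_i\in\bM_0$ be the vanishing cycles of $\bM$, and let $r_k\in\rho_0$ be the roots of the reflections of $\rho\otimes\eta$. Let $\alpha_i\in N_1$ and $\beta_k\in N_2$ be the classes of the paths with these coefficients.

The six paths form a basis of $H_1(D_1,*)$. This group maps isomorphically to $N_1\oplus\bM_0$, because $\partial D_1$ has no homology. So the $(\alpha_i,v_i)$ form a basis of $N_1\oplus\bM_0$. Likewise the $(r_k,\beta_k)$ form a basis of $\rho_0\oplus N_2$.

When $u'_k$ moves to $u_i$ along the two paths, $X$ acquires a node. By the Picard--Lefschetz formula, the monodromy group contains the reflection in
$$\theta_{ik}=\alpha_i\otimes r_k+v_i\otimes\beta_k .$$
By the previous paragraph these vectors span $V_L$. We have
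$$\theta_{ik}\cdot\theta_{il}=(\alpha_i\cdot\alpha_i)(r_k\cdot r_l),\qquad
\theta_{ik}\cdot\theta_{jk}=(\alpha_i\cdot\alpha_j)(r_k\cdot r_k).$$
For $i\ne j$ we have $\alpha_i\cdot\alpha_j=\pm\frac12\langle v_i,v_j\rangle$, as one sees by closing one path with half the boundary loop. Since $\bM$ and $\rho$ are irreducible, the graph of nonzero products of the $\theta_{ik}$ is connected. So the monodromy is irreducible on $V_L$. It preserves an indefinite real form, so it is infinite. Its Lie algebra $\fg\subset\bigwedge^2V_L$ is semisimple \cite{D1}.

Choose $\theta=\theta_{ik}$ with $\fg\theta\ne0$, and put $Y=\C\theta+\fg\theta$. Decomposing $\fg$ under the reflection in $\theta$ gives $\fg=(\theta\wedge Y)\oplus\fg_\theta$, where $\fg_\theta$ kills $\theta$. So $Y$ is $\fg$-stable and, taking brackets, $\bigwedge^2Y$ is an ideal of $\fg$. By semisimplicity $Y$ is nondegenerate of dimension at least three, hence a simple $\fg$-module. It meets its image under any of our reflections, and so equals that image. Thus $Y=V_L$ and $\fg=\mathfrak{so}(V_L)$.

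If the full monodromy algebra is smaller than $\bigoplus_\sigma\mathfrak{so}(V_\sigma)$, Goursat's lemma gives a monodromy equivariant isomorphism between two factors. It comes from an isometry $V_\sigma\to V_{\sigma'}$ which is equivariant up to sign. The sign is $+1$ on reflections. So $\sigma$ and $\sigma'$ agree on
$$\frac{4(\theta_{ik}\cdot\theta_{il})^2}{(\theta_{ik}\cdot\theta_{ik})(\theta_{il}\cdot\theta_{il})}
=2+L(\lambda_{kl})+L(\lambda_{kl})^{-1}\qquad(k<l\le3).$$
Here $\lambda_{12},\lambda_{23}$ is a basis of $\Lambda$ and $\lambda_{13}$ is their sum. These three numbers determine a character up to inversion. Hence $\sigma=\sigma'$, a contradiction.
\end{proof}

\tenv{Theorem}\label{main} {\it Let $m\ge3$. At a very general point of $\cB_m$, the abelian variety $A^+$ is simple of dimension $8\varphi(m)$, with endomorphism algebra $F$. Its Hodge group is the image of $\Res\Spin(V)$ in the half-spin representation. The Hodge conjecture holds for all its powers. The Hodge classes on these powers are not generated by divisor classes and Weil classes.}

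\begin{proof}
The Hodge group at a very general point contains the connected monodromy group \cite[7.5]{D2}. So the Hodge group of $V$ is $\Res SO(V)$. The $W^+_\sigma$ are then irreducible and pairwise non-isomorphic, which gives the endomorphism algebra. The dimension is $16[F:\Q]$. The Hodge conjecture follows from Theorem \ref{ks} and Lemma \ref{group}.

The group $\Res Sp(W^+)$ fixes the divisor classes on all powers. It commutes with all endomorphisms and has no characters, so it fixes the Weil classes too. It does not fix the projector of ${\rm Sym}^2_FW^+$ onto $\mathfrak{so}(V)$, which is a Hodge class of degree four.
\end{proof}

\section{Abelian varieties of Weil type}

Now take $m=3$, so that $F=\Q$ and $V\cong V_0$.

\tenv{Lemma}\label{torelli} {\it The period map of $V$ has rank $7$ at a general point.}

\begin{proof}
By \ref{ind} the data $(E,t_1,\dots,t_6)$ have seven moduli, so the Kodaira--Spencer map has rank seven. The generator of $H^0(K_X\otimes L)$ vanishes on a fibre $X_0$ over a point of order three. For general $X$ this fibre is smooth and the extension $0\to T_{X_0}\to T_X|_{X_0}\to\cO\to0$ is not split.

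The differential of the period map is induced by
$$H^1(T_X)\longrightarrow H^1(T_X(X_0))=H^1(\Omega^1_X\otimes L).$$
Its kernel comes from $H^0(T_X(X_0)|_{X_0})$, which is spanned by a vertical vector field. So the kernel lies in the image of $H^1(E,p_*T_{X/E})$. Contraction with the class of the zero section maps this group isomorphically onto $H^1(E,R^1p_*\cO_X)=H^2(\cO_X)$. Our deformations preserve that class, so they meet the kernel only in zero.
\end{proof}

\tenv{Lemma}\label{span} {\it Let $Z$ be a germ of complex submanifold of a projective space, of dimension at least two, contained in no hyperplane. Let $w_0=0$ be a hyperplane transverse to $Z$ at its base point. For general $w$ near $w_0$, the section $Z_w=Z\cap\{w=0\}$ spans the hyperplane $w=0$.}

\begin{proof}
We take $Z$ so that the $Z_w$ are connected, and work on affine cones. Suppose the assertion false. Over an open set of $w$, choose linear forms $\ell_w\notin\C w$, holomorphic in $w$, which vanish on $Z_w$ to the largest possible order $k\ge1$. Write $\ell_w=c_ww^k$ on $Z$.

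Let $R$ be the space of restrictions of linear forms to $Z_w$. Differentiating $k$ times with respect to $w$ shows that $c_wR^k\subset R$ on $Z_w$. Since $\dim Z_w>0$, we have $\dim R^k>\dim R$ for $k\ge2$. So $k=1$. Multiplication by $c_w$ then has an eigenvector in $R$, so $c_w$ equals a constant $c$ on $Z_w$. Now $\ell_w-cw$ vanishes to order at least two, a contradiction.
\end{proof}

\tenv{Theorem}\label{NL} {\it Let $T$ be a rational quadratic space of signature $(2,n)$, with $n\ge4$, which embeds in $V_0$; this is automatic if $n\le7$. The period domain of $T$ contains a locally closed submanifold of dimension $n-3$ at whose very general point the Hodge group is $SO(T)$ and the Hodge conjecture holds for all powers of the Kuga--Satake variety.}

\begin{proof}
We adapt Green's density argument for Noether--Lefschetz loci (see \cite[5.3.4]{V2}). By Lemma \ref{torelli} the local period image is a manifold $Z$ of dimension $7$. It spans $V_\C$ by Proposition \ref{mono}.

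At a point of $Z$, a general real vector $w_0$ of type $(1,1)$ has $w_0^\perp$ transverse to $Z$. The conclusion of Lemma \ref{span} fails only on a proper analytic subset. So there is a nonempty open cone of real negative vectors $w$ such that $Z\cap w^\perp$ contains a hypersurface of $Z$ spanning $w^\perp$. A quadric with a rational point has dense rational points. Hence this cone contains a rational $w$ whose norm is that of a given nonzero vector of $T^\perp$. By Witt's theorem $T$ embeds in $w^\perp$.

After $10-n$ such steps we have a copy of $T$ in $V$ and a submanifold of $Z$ of dimension $n-3$ spanning $T_\C$. A nonzero Hodge class in $T$, or a non-scalar Hodge endomorphism, confines the period to one of countably many proper linear subspaces. At a very general point there is neither, so the Hodge group is $SO(T)$ by Zarhin's theorem \cite{Za}. The Hodge conjecture holds for the powers of $A$, by Theorem \ref{ks} and Lemma \ref{group}. Since $C^+(T)\subset C(V)\cong W^{64}$, the Kuga--Satake variety of $T$ is an isogeny factor of a power of $A$.
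\end{proof}

\tenv{Corollary} {\it
{\rm (1)} For every imaginary quadratic field $K$ there is a five-dimensional family of abelian $16$-folds of Weil type whose very general member is simple with endomorphism algebra $K$.

{\rm (2)} For every definite quaternion algebra $D$ over $\Q$ there is a three-dimensional family of abelian eightfolds whose very general member is simple, with endomorphism algebra $D$ and with a form of $SO_8$ as Hodge group.

In both cases the families can be chosen so that the Hodge conjecture holds for all powers of the very general member. In particular its Weil classes, which are not polynomials in divisor classes, are algebraic.}

\begin{proof}
(1) Let $K=\Q(\sqrt{-d})$. Since $\langle1,d\rangle^{\oplus4}\cong\langle1\rangle^8$, we can apply Theorem \ref{NL} to
$$T=\Hyp\oplus\Hyp\oplus\langle-1,-d\rangle^{\oplus3},\qquad T^\perp=\langle-1,-d\rangle .$$
The field $C^+(T^\perp)=K$ acts on the $16$-fold $A^+$. Its two eigenspaces in $W^+_\C$ are the two half-spin representations of $\Spin(T)$. So the endomorphism algebra is $K$. The Hodge group has no characters, so $A^+$ is of Weil type. The unitary group of the polarization fixes the divisor classes and not the Weil classes.

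(2) Let $N_D$ be the norm form of $D$. Then $N_D\oplus N_D$ is a positive three-fold Pfister form, hence isometric to $\langle1\rangle^8$. Take $T=\Hyp\oplus\Hyp\oplus(-N_D)$ and $T^\perp=-N_D$. The algebra $C^+(T^\perp)=D\times D$ splits $A^+$ into two eightfolds. The complex first cohomology of each is twice a half-spin representation of $\Spin_8$. This gives the endomorphism algebra and the Hodge group. The Weil classes for the imaginary quadratic subfields of $D$ are fixed by $SO_8$ and not by $O_8$, which fixes the divisor classes.
\end{proof}

\end{document}
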